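# Completely bounded approximation in reduced amalgamated free products

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dykema proved that reduced amalgamated free products preserve exactness. For finite-dimensional amalgams we prove a quantitative strengthening, with sharp completely bounded approximation constants. In particular, every reduced free product of nuclear C\*-algebras has the completely contractive approximation property, free products of von Neumann algebras preserve the weak\* completely bounded approximation property with its constant, and Λ(G₁∗G₂) = max{Λ(G₁), Λ(G₂)} for all discrete groups.

## 1. Introduction

Let $B\subset A_i$ $(i\in I)$ be unital inclusions of C\*-algebras, with conditional expectations $\phi_i:A_i\to B$ whose GNS representations are faithful. Let $(A,\phi)=*_B(A_i,\phi_i)$ be the reduced amalgamated free product.

For a C\*-algebra $D$, let $\Lambda(D)\in[1,\infty]$ be the infimum of those $\lambda$ for which $\mathrm{id}_D$ is a point-norm limit of finite-rank maps of cb-norm at most $\lambda$. The conditions $\Lambda(D)<\infty$ and $\Lambda(D)=1$ are called the CBAP and the CCAP. One has
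$$\text{nuclear}\Rightarrow\text{CCAP}\Rightarrow\text{CBAP}\Rightarrow\text{exact}.$$
For a von Neumann algebra $N$, define $\Lambda_w(N)$ similarly, using normal finite-rank maps and point-weak\* convergence. The Cowling–Haagerup constant of a discrete group satisfies $\Lambda(G)=\Lambda(C_r^*G)=\Lambda_w(LG)$, and $G$ is weakly amenable when it is finite. See [BO, Chapter 12].

### Previous results

Dykema [D] proved that $A$ is exact if all the $A_i$ are exact. Other proofs appear in [DS, RX, H]. Zhao and Dong [ZD] recently proved the analogue for the weaker property of local reflexivity, with $B=\mathbb C$. For the stronger properties above, the best results I know are these.

* Ricard and Xu [RX] proved the CCAP for free products of finite-dimensional algebras, and $\Lambda_w=1$ for free products of injective von Neumann algebras. Extending [BP], they also proved that free products of groups with $\Lambda=1$ have $\Lambda=1$. Their general criterion needs approximations close to state-preserving unital completely positive (u.c.p.) maps, both in cb-norm and on $L^2$.
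* Freslon [F] extended this to quantum groups and finite-dimensional amalgams. Reckwerdt [R] and Borst [B] extended it to graph products. These results all concern the constant 1.
* Hasegawa [H, Theorem 5.2], following Ozawa, proved permanence of the CBAP when one of two factors contains the Jones projection.

Ricard and Xu asked whether reduced free products preserve the CCAP. Eckhardt [E] records that this was unknown even for nuclear factors. He shows that state-preserving finite-rank u.c.p. approximations need not exist, even on $M_2\otimes C[0,1]$. Whether free products preserve weak amenability is listed as open in [V].

### New results

Suppose $\dim B<\infty$, and fix a faithful tracial state $\tau$ on $B$. Let $M_i$ and $M$ be the von Neumann algebras generated by $A_i$ and $A$ in the GNS representations of $\tau\phi_i$ and $\tau\phi$. Thus $M$ is the von Neumann amalgamated free product of the $M_i$. We do not assume separability, or that these states are faithful or tracial.

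**Theorem.** *Let $B$ be finite-dimensional.*

**(A)** $\Lambda_w(M)=\sup_i\Lambda_w(M_i)$.

**(B)** $\sup_i\Lambda(A_i)\le\Lambda(A)\le\sup_i\max\{\Lambda(A_i),\Lambda_w(M_i)\}$.

**(C)** *For a given $i$, we have $\Lambda_w(M_i)\le\Lambda(A)$ in either of these cases:*

1. *$(A_i,\phi_i)$ occurs infinitely often in the family;*
2. *$B=\mathbb C$, and some $A_j$ with $j\ne i$ has a Haar unitary in the centralizer of $\phi_j$.*

*Hence the upper bound in (B) is an equality if every $i$ satisfies one of these conditions.*

**Corollary 1.** *Every reduced free product of nuclear C\*-algebras over a finite-dimensional subalgebra has the CCAP.*

**Corollary 2.** *For discrete groups $G_i$ with a common finite subgroup $F$,*
$$\Lambda(*_FG_i)=\sup_i\Lambda(G_i).$$
*The same formula holds for the fundamental group of a graph of groups with vertex groups $G_i$ and finite edge groups.*

**Corollary 3.** *Let $\omega$ be a state on a unital C\*-algebra $D$ with faithful GNS representation $\pi_\omega$. Then*
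$$\Lambda\big((D,\omega)*(C(\mathbb T),\mathrm{Haar})\big)=\max\{\Lambda(D),\Lambda_w(\pi_\omega(D)'')\}.$$
*Consequently, reduced free products over $\mathbb C$ always preserve the CCAP if and only if $\Lambda(D)=1$ implies $\Lambda_w(\pi_\omega(D)'')=1$ for all such $(D,\omega)$.*

I do not settle this last implication, which concerns a single algebra and no longer involves free products.

Some restriction on $B$ is necessary. The group $\mathbb Z^2\rtimes SL_2(\mathbb Z)$ is an amalgamated free product of virtually abelian groups and is not weakly amenable [BO, §12.3].

The proof has two main parts. Section 2 gives a criterion, valid for every $B$, under which the cb-norm of a free product of maps does not grow with word length. It also recovers Dykema's theorem. Section 3 shows that arbitrary normal approximations can be modified to satisfy this criterion.

The dilation in Section 2 is a variant of Popescu's Poisson kernel. The convexity arguments are modelled on Arveson's construction of quasicentral approximate units. Damping and truncation go back to Haagerup and are used in [RX], and the use of a complex parameter follows Pytlik and Szwarc.

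## 2. Free products of completely bounded maps

In this section $B$ is arbitrary. Put $A_i^\circ=\ker\phi_i$. Let $E_i=\xi_iB\oplus E_i^\circ$ be the GNS module of $\phi_i$. Write $\hat a=a\xi_i$, and let $e_i$ be the projection onto $\xi_iB$. The algebra $A$ acts on
$$E=\xi B\oplus\bigoplus_{d\ge1}\ \bigoplus_{i_1\ne i_2\ne\dots\ne i_d}E_{i_1}^\circ\otimes_B\dots\otimes_BE_{i_d}^\circ .$$
It is the closed span of $B$ and the *reduced words* $a_1\cdots a_d$, where $a_m\in A_{i_m}^\circ$ and consecutive indices differ.

Let $P_i$ be the projection onto the tensors beginning in $E_i^\circ$. Then
$$\text{the }P_i\text{ are mutually orthogonal and commute with }B,\qquad P_i^\perp aP_i^\perp=\phi_i(a)P_i^\perp\quad(a\in A_i).\tag{1}$$

Compression to $\xi B\oplus E_i^\circ$ gives a $\phi$-preserving conditional expectation $\mathbb E_i:A\to A_i$. Its GNS module is $E^{(i)}\otimes_BA_i$, where $E^{(i)}$ is spanned by $\xi B$ and the tensors not ending in $E_i^\circ$ [H, §2.2].

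### Domination

A *$B$-space* is a Hilbert space with a unital \*-representation of $B$. Let $\mathcal H$ be a $B$-space, let $D\supset B$ be a unital inclusion, and let $R:D\to\mathcal B(\mathcal H)$ be a $B$-bimodule map. For a positive operator $h$, write $R\prec h$ if
$$R=V^*\sigma(\cdot)W,\qquad V^*V\le h,\qquad W^*W\le h,$$
for some unital \*-representation $\sigma$ of $D$ and $B$-linear operators $V,W$. We use three facts.

* **(D1)** If $R\prec h$ and $R'\prec h'$, then $R+R'\prec h+h'$. Also $y^*(R(\cdot)\otimes1)y\prec y^*(h\otimes1)y$ for every bounded $B$-linear operator $y$ into a multiple of $\mathcal H$.
* **(D2)** If $R$ is completely positive, then $R\prec R(1)$.
* **(D3)** If $\dim B<\infty$, then $R\prec\|R\|_{cb}1$.

(D1) is immediate. For (D2), the Stinespring operator of a bimodule map is $B$-linear. For (D3), take the usual factorization with $\|V\|^2=\|W\|^2=\|R\|_{cb}$ [BO, Appendix B]. Replace $W$ by $\int_{U(B)}\sigma(u)Wu^*\,du$, and likewise $V$. For normal maps on a von Neumann algebra, all these constructions can be made with $\sigma$ normal.

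**Proposition 2.1.** *Let $\mathcal H$ be a $B$-space with mutually orthogonal projections $P_i$ commuting with $B$. Let $\mu\ge1$ and $\kappa<1$. For each $i$, let $U_i:A_i\to\mathcal B(\mathcal H)$ be a unital $B$-bimodule map, and let*
$$C_i,D_i:\mathcal H\to E_i\otimes_BP_i^\perp\mathcal H$$
*be $B$-linear operators with $C_i^*C_i=D_i^*D_i$. Assume:*

*(a) $C_ih=D_ih=\xi_i\otimes h$ for $h\in P_i^\perp\mathcal H$, and both operators map $P_i\mathcal H$ into $E_i^\circ\otimes_BP_i^\perp\mathcal H$ with norm at most $\kappa$;*

*(b) the map $R_i(a)=U_i(a)-C_i^*(a\otimes1)D_i$ satisfies $R_i\prec\mu(1-C_i^*C_i)$.*

*Then there is a map $\Phi:A\to\mathcal B(\mathcal H)$ with $\|\Phi\|_{cb}\le\mu$, with $\Phi(b)=b$ for $b\in B$, and with*
$$\Phi(a_1\cdots a_d)=U_{i_1}(a_1)\cdots U_{i_d}(a_d)$$
*for every reduced word.*

*Proof.* Write $R_i=V_i^*\sigma_i(\cdot)W_i$ as in (b), with $\sigma_i$ acting on $\mathcal K_i$. By (a) and (b), $V_i$ and $W_i$ vanish on $P_i^\perp\mathcal H$. Put $\mathcal H_0=(1-\sum_iP_i)\mathcal H$.

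Induce $\mathcal H_0$ through $\phi$ and each $\sigma_i$ through $\mathbb E_i$. The direct sum is a representation $\sigma$ of $A$ on
$$\mathcal G=(E\otimes_B\mathcal H_0)\oplus\bigoplus_i(E^{(i)}\otimes_B\mathcal K_i).$$
Let $\mathcal G_i$ be spanned by $\mathcal K_i=\xi\otimes\mathcal K_i$ and all tensors, in any summand, beginning in $E_i^\circ$. Then $\mathcal G=\mathcal H_0\oplus\bigoplus_i\mathcal G_i$. Identifying $\mathcal G_i^\perp$ with $\xi_i\otimes\mathcal G_i^\perp$, we have for each $i$
$$\mathcal G=\mathcal K_i\oplus(E_i\otimes_B\mathcal G_i^\perp),\qquad\sigma(a)=\sigma_i(a)\oplus(a\otimes1)\quad(a\in A_i).\tag{2}$$

*Step 1: a fixed point.* Call a $B$-linear operator $X:\mathcal H\to\mathcal G$ *graded* if it is the identity on $\mathcal H_0$ and maps each $P_i\mathcal H$ into $\mathcal G_i$. For such $X$, define a graded operator $X'$ by
$$X'h=W_ih\oplus(1\otimes X)D_ih\qquad(h\in P_i\mathcal H).$$
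If $\|X\|^2\le\mu$, then for these $h$,
$$\|X'h\|^2\le\mu(\|h\|^2-\|D_ih\|^2)+\mu\|D_ih\|^2=\mu\|h\|^2.$$
Graded operators are block diagonal, so $\|X'\|^2\le\mu$. Likewise $\|X_1'-X_2'\|\le\kappa\|X_1-X_2\|$. Hence there is a graded fixed point $W$ with $\|W\|^2\le\mu$. Construct $V$ in the same way from $V_i$ and $C_i$.

In the decomposition (2), we have for **all** $h\in\mathcal H$
$$Wh=W_ih\oplus(1\otimes W)D_ih,\qquad Vh=V_ih\oplus(1\otimes V)C_ih.\tag{3}$$
Indeed, on $P_i^\perp\mathcal H$ these identities follow directly from (a).

*Step 2: single letters.* Put $\Phi=V^*\sigma(\cdot)W$, so that $\|\Phi\|_{cb}\le\mu$. The operator $Y=V^*W-1$ commutes with $B$ and the $P_i$, and vanishes on $\mathcal H_0$. By (2) and (3),
$$\Phi(a)=U_i(a)+C_i^*(a\otimes Y)D_i\qquad(a\in A_i).$$
Taking $a=1$ gives $\|YP_i\|\le\kappa\|Y\|$ for every $i$. Thus $Y=0$, so $V^*W=1$ and $\Phi|_{A_i}=U_i$.

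*Step 3: words.* Put $\mathcal N_i=\mathcal G_i\cap\ker V^*$. We claim that
$$\sigma(a)Wh-WU_i(a)h\in\mathcal N_i\quad(a\in A_i,\ h\in\mathcal H),\qquad \sigma(A_i^\circ)\mathcal N_j\subset\mathcal N_i\quad(j\ne i).\tag{4}$$

Let $g$ be the vector in the first assertion. Step 2 gives $V^*g=0$. By (2) and (3), the component of $g$ in $E_i\otimes_B\mathcal G_i^\perp$ lies in the range of $1\otimes W$. Its component in $\mathcal G_i^\perp$ is therefore $Wh'$ for some $h'\in P_i^\perp\mathcal H$. Then $h'=V^*Wh'=P_i^\perp V^*g=0$, so $g\in\mathcal N_i$.

For the second assertion, take $a\in A_i^\circ$ and $g\in\mathcal N_j$. Then $\sigma(a)g=\hat a\otimes g\in\mathcal G_i$, and (3) gives $V^*(\hat a\otimes g)=C_i^*(\hat a\otimes V^*g)=0$.

By (4) and induction on $d$,
$$\sigma(a_1\cdots a_d)Wh-WU_{i_1}(a_1)\cdots U_{i_d}(a_d)h\in\mathcal N_{i_1}.$$
Applying $V^*$ finishes the proof. ∎

### Constructing $C_i$ and $D_i$

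Suppose that the $A_i$ act unitally on $\mathcal H$, that these actions agree on $B$, and that (1) holds on $\mathcal H$. Then
$$J_i:E_i\otimes_BP_i^\perp\mathcal H\to\mathcal H,\qquad\hat a\otimes h\mapsto ah,$$
is an $A_i$-linear isometry. Put $j_i(y)=J_i(y\otimes1)J_i^*$ for $y\in\mathcal L(E_i)$, and $Z_i=j_i(1)$. The projection $Z_i$ commutes with $A_i$, and $j_i(a)=aZ_i$ for $a\in A_i$.

Let $k,k'\in\mathcal L(E_i)$ commute with $B$ and $e_i$. Assume that both are the identity on $\xi_iB$, that both have norm at most $\kappa$ on $E_i^\circ$, and that $kk^*=k'k'^*$. Then $C_i=(k^*\otimes1)J_i^*$ and $D_i=(k'^*\otimes1)J_i^*$ satisfy (a) and $C_i^*C_i=D_i^*D_i$. Moreover,
$$R_i(a)=U_i(a)-j_i(kak'^*),\qquad1-C_i^*C_i=j_i(1-kk^*)+Z_i^\perp.\tag{5}$$

The simplest case gives Dykema's theorem one exact sequence at a time. This consequence can also be deduced from Hasegawa's universal property for the relations (1) [H].

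**Corollary 2.2.** *Let $\mathcal J$ be an ideal of a C\*-algebra $\mathcal C$, and put $Q=\mathcal C/\mathcal J$. If minimal tensoring with each $A_i$ preserves exactness of $0\to\mathcal J\to\mathcal C\to Q\to0$, then so does minimal tensoring with $A$.*

*Proof.* In the setting of (5), take $0<r<1$, $U_i(a)=(1-r)\phi_i(a)+ra$ and $k=k'=e_i+re_i^\perp$. Then
$$R_i(a)=j_i\big((r-r^2)e_i^\perp ae_i^\perp+(1-r)\phi_i(a)e_i^\perp\big)+U_i(a)Z_i^\perp$$
is completely positive. By (D2), Proposition 2.1 applies with $\mu=1$. Letting $r\to1$ shows that representations satisfying (1) extend to the reduced free product.

We may assume that $\mathcal C$ is unital. Put $\mathcal T=C^*(A,P_i:i\in I)\subset\mathcal L(E)$, and represent $(\mathcal T\otimes\mathcal C)/(\mathcal T\otimes\mathcal J)$ faithfully. This algebra contains $(A\otimes\mathcal C)/(A\otimes\mathcal J)$. By hypothesis it contains each $A_i\otimes Q$, and these algebras satisfy (1) over $B\otimes Q$. Their reduced free product is $A\otimes Q$. The first paragraph therefore supplies an inverse to the canonical map $(A\otimes\mathcal C)/(A\otimes\mathcal J)\to A\otimes Q$. ∎

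## 3. Improving the approximations on one factor

From now on $B$ is finite-dimensional. In this section we fix $N=M_i$ and drop the index $i$. Thus $N$ acts on $H=L^2(N,\omega)$, where $\omega=\tau\phi$, with cyclic vector $\xi$. The projection $e$ onto $B\xi$ has finite rank. The expectation $\phi$ extends normally to $N$, and $exe=\phi(x)e$.

The algebra $\mathcal L(E_i)$ is the commutant in $\mathcal B(H)$ of the right action of $B$. The state $\omega$ is invariant under conjugation by $U(B)$.

Fix $\lambda>\Lambda_w(N)$. Write $S_\alpha\Rightarrow\mathrm{id}$ if $\|f\circ S_\alpha-f\|\to0$ for every $f\in N_*$. This convergence is preserved when we pass to convex combinations of tails of a net.

**Lemma 3.1.** *Let $\Delta_\alpha:N\to\mathcal K(H)$ be a cb-bounded net of finite-rank maps, with $\|f\circ\Delta_\alpha\|\to0$ for every $f\in\mathcal B(H)_*$. Then $\Delta_\alpha\to0$ weakly in the Banach space $CB(N,\mathcal B(H))$.*

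*Proof.* Embed the operator space $N^*$ completely isometrically in some $\mathcal B(L)$. The finite-rank maps $N\to\mathcal K(H)$, with the cb-norm, then form a subspace of $\mathcal B(L)\otimes_{\min}\mathcal K(H)$. By Hahn–Banach it suffices to test against a bounded functional $F$ on this C\*-algebra.

The projections $1\otimes q$, with $q$ of finite rank, form an approximate unit. Hence $F((1\otimes q)\,\cdot\,(1\otimes q))\to F$ in norm. For each fixed $q$, the hypothesis gives $\|q\Delta_\alpha(\cdot)q\|_{cb}\to0$. Thus $F(\Delta_\alpha)\to0$. ∎

Call $S:N\to N$ *regular* if it is a normal, finite-rank, unital, \*-preserving $B$-bimodule map such that $\phi S=\phi$, $\|S\|_{cb}\le\lambda$, and
$$s(x\xi)=S(x)\xi$$
defines a bounded operator on $H$. In that case $s$ has finite rank, commutes with both actions of $B$, and satisfies $se=es=e$.

**Lemma 3.2.** *There are regular maps $S_\alpha\Rightarrow\mathrm{id}$ with $\|s_\alpha\|\le\lambda+3$.*

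*Proof.* Choose $\Lambda_w(N)<\lambda_0<\lambda_1<\lambda$. The support $p$ of $\omega$ commutes with $B$, so $\tilde B=C^*(B,p)$ is finite-dimensional. Note that $p\xi=\xi$ and $\phi(xp)=\phi(x)$.

*Step 1: normalization.* Start with normal finite-rank approximations $T_\alpha$ of cb-norm at most $\lambda_0$. By Mazur's theorem in $N_*$, we may assume $T_\alpha\Rightarrow\mathrm{id}$. Replace each map by its \*-preserving part, and then by
$$x\mapsto\iint_{U(\tilde B)^2}u^*T_\alpha(uxv)v^*\,du\,dv.$$
These are \*-preserving finite-rank $\tilde B$-bimodule maps. Convergence is retained because $U(\tilde B)$ is norm compact. After taking further convex combinations, $b_\alpha=T_\alpha(1)\to1$ σ-strongly.

Put $\delta=\lambda_1-\lambda_0$ and $g_\alpha=1_{[1-\delta,1+\delta]}(b_\alpha)$. Both $b_\alpha$ and $g_\alpha$ commute with $\tilde B$. Since $1-g_\alpha\le\delta^{-2}(1-b_\alpha)^2$, we have $g_\alpha\to1$ σ-strongly. Replace $T_\alpha$ by
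$$x\mapsto g_\alpha T_\alpha(x)g_\alpha+\phi(x)(1-g_\alpha)+\phi(x)g_\alpha(1-b_\alpha).$$
The first two terms lie in orthogonal corners, and the third has cb-norm at most $\delta$. We now have unital, \*-preserving, normal, finite-rank $B$-bimodule maps with
$$T_\alpha\Rightarrow\mathrm{id},\qquad\|T_\alpha\|_{cb}\le\lambda_1,\qquad T_\alpha(xp)\xi=T_\alpha(x)\xi.$$

*Step 2: an approximate $L^2$ bound.* Fix $0<\varepsilon<1$. Apply Lemma 3.1 to the maps $x\mapsto(T_\alpha(x)-qx)e$, indexed by $\alpha$ and finite-rank projections $q\uparrow1$. Mazur's theorem gives a convex combination $T$ from any prescribed tail of $(T_\alpha)$, and a contraction $t$, such that the normal map $x\mapsto(T(x)-tx)e$ has cb-norm at most $\varepsilon$.

Factoring this map through a normal representation, we obtain a normal positive functional $\chi$ with $\|\chi\|\le1$ and
$$\|T(x)\xi\|\le\|x\|_\omega+\varepsilon\|x\|_\chi,\qquad\text{where }\|x\|_\chi=\chi(x^*x)^{1/2}.\tag{6}$$
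Neither $\|T(x)\xi\|$ nor $\|x\|_\omega$ changes when $x$ is replaced by $xpu$ with $u\in U(B)$. We may therefore replace $\chi$ by $\int\chi(u^*p\,\cdot\,pu)\,du$. So assume that $\chi$ is supported under $p$ and invariant under conjugation by $U(B)$.

*Step 3: change of density.* Put $\psi=\omega+\varepsilon\chi\ge\omega$. Sakai's Radon–Nikodym theorem [S, §1.24], applied in $pNp$, gives $0\le c_0\le p$ with $\omega=\psi(c_0\,\cdot\,c_0)$. Since $\omega(p-c_0^2)=\varepsilon\chi(c_0^2)$, we get
$$\|xc_0\|_\psi\le\|x\|_\omega\quad(x\in N),\qquad\omega(p-c_0)\le\varepsilon.\tag{7}$$
These conditions on $c_0$ are convex and invariant under conjugation by $U(B)$. After averaging, $c_0$ satisfies (7) and commutes with $B$. Set
$$c=c_0+1-p,\qquad\gamma(x)=cxc+\phi(x)(1-c^2),\qquad S=T\gamma.$$
The map $\gamma$ is a normal u.c.p. $B$-bimodule map. By (6) and (7),
$$\|T(cxc)\xi\|\le2\|xc\|_\psi\le2\|x\xi\|.$$
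Also
$$\|T(\phi(x)(1-c^2))\xi\|=\|T(1-c^2)\phi(x)\xi\|\le\lambda\|x\xi\|.$$

As $\varepsilon\to0$, (7) and faithfulness of $\omega$ on $pNp$ give $c\to1$ σ-strongly. Hence $\gamma\Rightarrow\mathrm{id}$. Letting the tail in Step 2 advance as well, we obtain a net $S\Rightarrow\mathrm{id}$.

Finally, replace $S$ by $S+\phi-\phi S$. This map preserves $\phi$ and has $L^2$ bound $\lambda+3$. Since $B$ is finite-dimensional, $\|\phi-\phi S\|_{cb}\to0$, so its cb-norm is eventually at most $\lambda$. ∎

Let $\mathcal Q$ be the set of finite-rank projections $q\ge e$ on $H$ commuting with both actions of $B$. It is directed and increases to 1. For a regular map $S$ and $q\in\mathcal Q$, define
$$\Theta_{S,q}(x)=qxq+q^\perp S(x)q^\perp\in\mathcal B(H).$$
Let $\mathcal S_\varepsilon$ be the set of regular maps $S$ for which there are finitely many regular maps $S_n$, projections $q_n\in\mathcal Q$ and convex coefficients $\theta_n$ $(n\ge1)$ with
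$$\Big\|S-\sum_n\theta_n\Theta_{S_n,q_n}\Big\|_{cb}\le\varepsilon,\qquad\Big\|s-\sum_n\theta_nq_n\Big\|\le\varepsilon.\tag{8}$$
This set is convex. It contains $\phi$, since $\phi=\Theta_{\phi,e}$.

**Lemma 3.3.** *For every $\varepsilon>0$, the identity lies in the point-σ-strong closure of $\mathcal S_\varepsilon$.*

*Proof.* Take $S_\alpha$ from Lemma 3.2 and consider the product net indexed by $(\alpha,q)$. The maps
$$(S_\alpha-\Theta_{S_\alpha,q})(x)=qS_\alpha(x)+q^\perp S_\alpha(x)q-qxq$$
satisfy the hypotheses of Lemma 3.1, so they tend weakly to zero. The compact operators $s_\alpha-q$ are uniformly bounded and tend to zero in the weak operator topology. Hence they tend weakly to zero in $\mathcal K(H)$.

Apply Mazur's theorem to the pairs $(S_\alpha-\Theta_{S_\alpha,q},\,s_\alpha-q)$. It follows that every tail of $(S_\alpha)$ has a convex combination in $\mathcal S_\varepsilon$. So the identity lies in the point-weak\* closure of $\mathcal S_\varepsilon$. By convexity this is also its point-σ-strong closure. ∎

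The next estimate gives the sharp constant.

**Lemma 3.4.** *Let $\frac12<r<1$, $\varepsilon=(1-r)^2$ and $S\in\mathcal S_\varepsilon$. For complex $z$ with $|z|\le1-\varepsilon$, put*
$$k_z=(1-z)e+zs,\qquad\rho_z(x)=(1-z)\phi(x)+zS(x)-k_zxk_{\bar z}^*.$$
*Then $\|k_ze^\perp\|\le1-\varepsilon^2$, and*
$$\rho_z\prec\mu'(1-k_zk_z^*),\qquad\rho_r\prec\mu_r(1-k_rk_r^*),$$
*where $\mu'=(\lambda+3)/\varepsilon^2$ and $\mu_r=\lambda(1+10(1-r))$.*

*Proof.* We have $k_z=e+zse^\perp$ and $\|s\|\le1+\varepsilon$, which gives the norm bound.

The operator $k_z$ implements the $B$-bimodule map $(1-z)\phi+zS$ on $H$, and $k_{\bar z}^*e=e$. Hence $\rho_z(x)b\xi=0$ for $b\in B$. Since $\rho_z(x)^*=\rho_{\bar z}(x^*)$, it follows that
$$\rho_z=e^\perp\rho_z(\cdot)e^\perp.\tag{9}$$
Now $\|\rho_z\|_{cb}\le\lambda+3$ and $1-k_zk_z^*\ge\varepsilon^2e^\perp$. The first domination follows from (D1) and (D3).

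For the second, take the data in (8). Add $S_0=\phi$ and $q_0=e$, and use the weights $\eta_0=1-r$ and $\eta_n=r\theta_n$ for $n\ge1$. Put $t=\sum_{n\ge0}\eta_nq_n$. Then $e\le t\le1$ and $\|k_r-t\|\le\varepsilon$. The identity
$$\sum_n\eta_nq_nxq_n-txt=\sum_n\eta_n(q_n-t)x(q_n-t)$$
and (8) give
$$\rho_r(x)=\sum_n\eta_n(q_n-t)x(q_n-t)+\sum_n\eta_nq_n^\perp S_n(x)q_n^\perp+\Delta(x),\qquad\|\Delta\|_{cb}\le3\varepsilon.$$
Both sums are normal $B$-bimodule maps with values in $e^\perp\mathcal B(H)e^\perp$. By (9), so is $\Delta$.

By (D1)–(D3), the three terms are dominated by $t-t^2$, $\lambda(1-t)$ and $3\varepsilon e^\perp$, respectively. Since $\lambda\ge1$,
$$t-t^2+\lambda(1-t)+3\varepsilon e^\perp\le\lambda(1-t^2)+3\varepsilon e^\perp\le\lambda(1-k_rk_r^*)+5\lambda\varepsilon e^\perp.$$
Finally, $\|k_re^\perp\|\le r+\varepsilon\le(1+r)/2$. Thus $e^\perp\le\frac2{1-r}(1-k_rk_r^*)$, which gives the constant $\mu_r$. ∎

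## 4. Proof of (A) and (B)

The lower bounds follow from the expectations $\mathbb E_i$. Being compressions, these extend to normal conditional expectations $M\to M_i$.

For the upper bounds, assume that the relevant supremum is finite and fix $\lambda$ strictly larger. Choose $\frac12<r<1$, put $\varepsilon=(1-r)^2$, and choose a finite set $I_0\subset I$. For $i\in I_0$, choose a map $S_i\in\mathcal S_\varepsilon$ on $M_i$. For $i\notin I_0$, put $S_i=\phi_i$.

**Setting for (A).** Replacing $A_i$ by $M_i$ does not change $M$, so assume $A_i=M_i$. Let $\mathcal H=E\otimes_BL^2(B,\tau)=L^2(A,\tau\phi)$, with cyclic vector $\Omega$. Put $\mathcal R=M$ and $T_i=S_i$.

**Setting for (B).** Let $\mathcal H$ carry the universal representation of $\mathcal T=C^*(A,P_i:i\in I)$. Put $\mathcal R=A^{**}\subset\mathcal T^{**}\subset\mathcal B(\mathcal H)$. Let $w_i\in A_i^{**}$ be the central projection for which the GNS representation identifies $w_iA_i^{**}$ with $M_i$. Let $\iota_i:M_i\to w_iA_i^{**}$ be the inverse identification.

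The identity of $A_i$ is a point-norm limit of unital finite-rank $B$-bimodule maps of cb-norm at most $\lambda$. To see this, average approximations with a smaller bound over $U(B)^2$, and replace each resulting map $L$ by $L+\phi_i(\cdot)(1-L(1))$. Choose such a map $L_i$ for $i\in I_0$, and put $L_i=\phi_i$ otherwise. Define
$$T_i(a)=\iota_i(S_i(a))+(1-w_i)L_i(a)\in A_i^{**}\subset A^{**}.$$
Allowing values in the bidual avoids the obstruction found in [E].

In both settings, $T_i:A_i\to\mathcal R$ is a unital finite-rank $B$-bimodule map with $\|T_i\|_{cb}\le\lambda$. It equals $\phi_i$ for $i\notin I_0$. The relations (1) hold on $\mathcal H$.

### The free product maps

The $B$-space $P_i^\perp\mathcal H$ embeds in a multiple of $L^2(B,\tau)$. Hence $j_i(y)=v_i^*(y\otimes1)v_i$ for a $B$-linear partial isometry $v_i$ from $\mathcal H$ into a multiple of $L^2(A_i,\tau\phi_i)$. So $j_i$ is normal, and it preserves domination by (D1).

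By normality, the identity $j_i(a)=aZ_i$ extends to $A_i^{**}$, acting on $E_i$ through the GNS representation. Thus, in both settings, $T_i(a)$ commutes with $Z_i$ and
$$T_i(a)Z_i=j_i(S_i(a)).$$

For $|z|\le1-\varepsilon$, put $U_{i,z}=(1-z)\phi_i+zT_i$. Use (5) with the operators $k=k_{i,z}$ and $k'=k_{i,\bar z}$ from Lemma 3.4. This gives
$$R_i(a)=j_i(\rho_{i,z}(a))+Z_i^\perp U_{i,z}(a)Z_i^\perp.$$
We have $\|U_{i,z}\|_{cb}\le\lambda+2\le\mu'$ and $\|U_{i,r}\|_{cb}\le\lambda\le\mu_r$. By Lemma 3.4, (D1), (D3) and (5), Proposition 2.1 applies with $\mu=\mu'$. When $z=r$, it applies with $\mu=\mu_r$.

We obtain maps $\Phi_z:A\to\mathcal R$ fixing $B$, with
$$\Phi_z(a_1\cdots a_d)=z^dT_{i_1}(a_1)\cdots T_{i_d}(a_d),\qquad\|\Phi_z\|_{cb}\le\mu',\qquad\|\Phi_r\|_{cb}\le\mu_r.\tag{10}$$

### Truncation and convergence

For $x$ in the span of $B$ and the reduced words, $\Phi_z(x)$ is a polynomial in $z$. Let $\Psi_d(x)$ be its $d$-th coefficient. Cauchy's estimate, at every matrix level, gives
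$$\|\Psi_d\|_{cb}\le\mu'(1-\varepsilon)^{-d}.$$
So $\Psi_d$ extends to $A$, and $\Phi_z=\sum_dz^d\Psi_d$ in cb-norm for $|z|<1-\varepsilon$.

Each $\Psi_d$ has finite rank. Indeed, $\Psi_0=\phi$, and for $d\ge1$ the range is spanned by products of $d$ elements of the finite-dimensional space $\sum_{i\in I_0}T_i(A_i)$. Since $r<1-\varepsilon$, the map $\Phi_r$ is a cb-norm limit of finite-rank maps.

Now fix finitely many reduced words. Choose $r$ close to 1, and let $I_0$ contain all their indices. Then choose the $S_i$ by Lemma 3.3, and the $L_i$ in setting (B), so that $T_i(a)$ is σ-strongly close to $a$ for each letter involved. Multiplication is jointly strongly continuous on bounded sets. By (10), we obtain a net of maps $\Phi_r$ with
$$\limsup\|\Phi_r\|_{cb}\le\lambda,\qquad\Phi_r(x)\to x\ \text{ strongly for every }x\in A.\tag{11}$$

### End of the proof of (B)

Let $\lambda'>\lambda$. By (11) and truncation, the inclusion $A\to A^{**}$ is a point-weak\* limit of finite-rank maps of cb-norm at most $\lambda'$.

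Each $A_i$ has the CBAP and so is exact. By Dykema's theorem, or Corollary 2.2, $A$ is exact. By Kirchberg's theorem [BO, Chapter 9], $A$ is therefore locally reflexive: the inclusion of any finite-dimensional subspace of $A^{**}$ is a point-weak\* limit of complete contractions into $A$.

Composing with these contractions gives finite-rank maps $A\to A$, of cb-norm at most $\lambda'$, that converge point-weakly to the identity. Convex combinations converge in the point-norm topology. Hence $\Lambda(A)\le\lambda'$, which proves (B). ∎

### End of the proof of (A)

**Lemma 4.1.** *Let $N$ be a von Neumann algebra with a cyclic vector $\xi$. Suppose there are normal finite-rank maps $S_\alpha:N\to N$ with $\|S_\alpha\|_{cb}\le\lambda$ and $S_\alpha(x)\xi\to x\xi$ for every $x\in N$. Then $\Lambda_w(N)\le\lambda$.*

*Proof.* Let $p\in N$ be the projection onto $\overline{N'\xi}$. Then $S_\alpha(x)p\to xp$ strongly. Since $\xi$ is cyclic, $p$ has central support 1. So there are partial isometries $v_m\in N$ with $v_m^*v_m\le p$ and $\sum_mv_mv_m^*=1$. For a finite set $F$ of indices, the maps
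$$x\mapsto\sum_{m,n\in F}v_mS_\alpha(v_m^*xv_n)v_n^*$$
are normal, have finite rank, and have cb-norm at most $\lambda$. They converge point-strongly to $x\mapsto q_Fxq_F$, where $q_F=\sum_{m\in F}v_mv_m^*$. Finally, $q_F\uparrow1$. ∎

In setting (A), the representations $\sigma_i$ in Proposition 2.1 can be taken normal. Since $\phi$ and the $\mathbb E_i$ extend normally to $M$, so does the induced representation $\sigma$. Hence each $\Phi_z$ extends normally to $M$.

By Kaplansky density, normal extension preserves cb-norms. The maps admitting such an extension therefore form a closed subspace of $CB(A,M)$, and this subspace contains the Taylor coefficients $\Psi_d$. Thus $\Phi_r$ is a cb-norm limit of normal finite-rank maps on $M$.

It remains to check convergence on all of $M$. The operators $k_{i,r}|_{E_i^\circ}$ are $B$-bimodular contractions. Their tensor products, together with the identity on $\xi B$, define a contraction $\Gamma$ on $\mathcal H$. By (10), $\Phi_r(x)\Omega=\Gamma x\Omega$ on $B$ and on reduced words. By normality this holds for every $x\in M$.

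Along the net (11), the contractions $\Gamma$ converge to the identity on $A\Omega$, hence strongly. So $\Phi_r(x)\Omega\to x\Omega$ for every $x\in M$. Truncation and Lemma 4.1 give $\Lambda_w(M)\le\lambda'$ for every $\lambda'>\lambda$. This proves (A). ∎

## 5. Proof of (C) and the corollaries

Fix $i$ as in (C), and let $\xi$ be the GNS vector of $\tau\phi_i$. There are unital \*-homomorphisms $\alpha_m:A_i\to A$, state-preserving u.c.p. maps $\beta_m:A\to A_i$, and mutually orthogonal projections $Q_m$ on $L^2(A,\tau\phi)$, for $m\ge1$, such that
$$\beta_m\alpha_m=\mathrm{id},\qquad Q_m^\perp\alpha_m(x)Q_m^\perp=\phi_i(x)Q_m^\perp.$$
In case 1, use the copies of $A_i$, their expectations, and their projections from (1). In case 2, let $u\in A_j$ be the Haar unitary. It also centralizes $\phi=\phi_j\mathbb E_j$. Take
$$\alpha_m=\operatorname{Ad}u^m,\qquad\beta_m=\mathbb E_i\circ\operatorname{Ad}u^{-m},\qquad Q_m=u^mP_iu^{-m}.$$
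These projections are orthogonal because $P_i\le P_j^\perp$ and $P_j^\perp u^mP_j^\perp=0$ for $m\ne0$.

Choose $K$ with $\|b\|\le K\tau(b)$ for $b\in B_+$. For $y\ge0$ and a projection $Q$, we have $y\le2QyQ+2Q^\perp yQ^\perp$. Hence
$$\Big\|\frac1n\sum_{m=1}^n\alpha_m(x^*x)\Big\|\le\frac2n\|x\|^2+2K\|x\xi\|^2\qquad(x\in A_i).$$

Assume $\Lambda(A)<\lambda<\infty$, and let $T:A\to A$ have finite rank with $\|T\|_{cb}\le\lambda$. Factoring $T$ through a representation gives a state $\chi$ with $\|T(y)\Omega\|^2\le\lambda^2\chi(y^*y)$. Put
$$S=\frac1n\sum_{m=1}^n\beta_mT\alpha_m.$$
Then $S$ has finite rank and $\|S\|_{cb}\le\lambda$. The $\beta_m$ are $L^2$-contractions by the Schwarz inequality, so
$$\|S(x)\xi\|^2\le\lambda^2\Big(\frac2n\|x\|^2+2K\|x\xi\|^2\Big).\tag{12}$$
By Kaplansky density, (12) also holds for the normal finite-rank extension $S^{**}:A_i^{**}\to A_i$.

Let $x_1,\dots,x_l$ be contractions in $M_i$, and fix $n$. Choose contractions $a_k\in A_i$ with $\|(x_k-a_k)\xi\|\le n^{-1/2}$. Then choose $T$ so close to the identity on the elements $\alpha_m(a_k)$, $m\le n$, that $\|S(a_k)-a_k\|\le n^{-1/2}$.

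Let $\iota_i:M_i\to A_i^{**}$ be as in Section 4. Applying (12) to $\iota_i(x_k)-a_k$ gives
$$\|(S^{**}\iota_i(x_k)-x_k)\xi\|\le\frac{\lambda\sqrt{8+2K}+2}{\sqrt n}.$$
The maps $S^{**}\iota_i:M_i\to A_i\subset M_i$ are normal, have finite rank, and have cb-norm at most $\lambda$. Lemma 4.1 gives $\Lambda_w(M_i)\le\lambda$, proving (C). ∎

**Proof of Corollary 1.** If $A_i$ is nuclear, then $M_i$ is semidiscrete by the theorems of Connes and Choi–Effros [BO, Chapter 9]. So $\Lambda(A_i)=\Lambda_w(M_i)=1$, and (B) applies. ∎

**Proof of Corollary 2.** For amalgamated products, apply (A) to $L(*_FG_i)=*_{LF}\,LG_i$.

An HNN extension of a group $G$ over finite subgroups has the form $G_\infty\rtimes\mathbb Z$. Here $G_\infty$ is an increasing union of iterated amalgamated products of copies of $G$ over finite subgroups. The constant of a directed union of groups is the supremum of their constants, as one sees by extending multipliers by zero. So $\Lambda(G_\infty)=\Lambda(G)$. Crossed products by $\mathbb Z$ preserve $\Lambda$ [SS], so the HNN extension also has constant $\Lambda(G)$. Finite graphs of groups now follow by induction on the number of edges, and arbitrary graphs by directed unions. ∎

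**Proof of Corollary 3.** The formula follows from (B) and case 2 of (C), since $\Lambda(C(\mathbb T))=\Lambda_w(L^\infty(\mathbb T))=1$. It gives the "only if" assertion, and (B) gives the converse. ∎
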